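\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{coro}[prop]{Corollary}
\newtheorem{lemm}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{rema}[prop]{Remark}
\newtheorem{exam}[prop]{Example}
\numberwithin{equation}{section}

\newcommand\cA{{\mathcal A}}
\newcommand\cF{{\mathcal F}}
\newcommand\cO{{\mathcal O}}
\newcommand\cS{{\mathcal S}}
\newcommand\bA{{\mathbb A}}
\newcommand\bG{{\mathbb G}}
\newcommand\bP{{\mathbb P}}
\newcommand\bQ{{\mathbb Q}}
\newcommand\bR{{\mathbb R}}
\newcommand\bZ{{\mathbb Z}}
\newcommand\Ad{{\mathbf A}}
\newcommand\rR{{\mathrm R}}

\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Nm}{N}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\disc}{disc}

\begin{document}
\title[Weak approximation]{Weak approximation on sextic Ch\^atelet surfaces}
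\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove weak approximation for universal torsors with a rational point over the surfaces $y^2-az^2=P(x)$, with $P$ separable of degree $5$ or $6$, over any number field. We deduce that over $\bQ$, for fixed $a$, the Hasse principle and weak approximation hold for $100\%$ of sextics $P$.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec.intro}
Let $X$ be a smooth projective geometrically rational surface over a number field $k$. A conjecture of Colliot-Th\'el\`ene and Sansuc predicts that $X(k)$ is dense in the Brauer--Manin set $X(\Ad_k)^{\Br}$. Their theory of descent \cite{CTS87} reduces the conjecture to two properties of the universal torsors over $X$:
\begin{itemize}
\item {\bf Condition (H)}: they satisfy the Hasse principle;
\item {\bf Condition (W)}: those with a rational point satisfy weak approximation.
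\end{itemize}
The standard test cases are conic bundles over $\bP^1$, and among them the generalized Ch\^atelet surfaces
\begin{equation}
\label{eqn.chatelet}
y^2-az^2=P(x),\qquad a\in k^\times,\quad P\in k[x]\text{ separable}.
\end{equation}

The conjecture is known for conic bundles with at most five singular geometric fibers \cite{CTSSD}, \cite{CT90}, \cite{SalSk}, which covers \eqref{eqn.chatelet} for $\deg P\le 4$. It follows in general from Schinzel's hypothesis (see \cite{CTS82} for \eqref{eqn.chatelet}), and it holds over $\bQ$ when all singular fibers lie over rational points \cite{BMS}. The first open case of \eqref{eqn.chatelet} is $\deg P=5$ or $6$, where there are six singular fibers. Here Swinnerton-Dyer \cite{SD} treated products of a quadratic and a quartic polynomial.

Weaker properties are known in this range. A surface \eqref{eqn.chatelet} with six singular fibers and a rational point is unirational \cite{Mestre}, \cite{KM}. For the closely related del Pezzo surfaces of degree $2$, weak approximation away from a finite set of places is studied in \cite{DSW}. Rational points on random members of the family \eqref{eqn.chatelet} are constructed in \cite{SS}, \cite{BST}, \cite{Diao}. None of these results determines the closure of $X(k)$ in $X(\Ad_k)$.

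For at most five singular fibers, Condition {\bf (W)} has a geometric explanation, in that the torsors in question are rational; see \cite{CTS87}, \cite{TZ}. This explanation fails for conic bundles with six singular fibers, whose torsors need not be retract rational \cite{STZ}.

In this note, we prove Condition {\bf (W)} for all surfaces \eqref{eqn.chatelet} with $\deg P=5$ or $6$, over every number field and with no assumption on the factorization of $P$ (Theorem~\ref{thm.torsor}). This has the following consequences.
\begin{itemize}
\item An adelic point $(M_v)$ lies in the closure of $X(k)$ if and only if some rational point is Brauer equivalent to $M_v$ for every $v$ (Theorem~\ref{thm.main}). In particular, the conjecture can be established for a given surface by exhibiting finitely many rational points. For instance, $y^2+z^2=x^5-x-1$ satisfies weak approximation over $\bQ$.
\item For $k=\bQ$ and fixed $a$, the full conjecture holds for $100\%$ of integral polynomials $P$ of degree $6$, ordered by height (Theorem~\ref{thm.random}).
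\end{itemize}
We do not prove Condition {\bf (H)}, so the conjecture remains open for an arbitrary individual sextic.

The main observation is that a rational point on the torsor produces a second fibration, unrelated to the conic bundle. Its base is the Grassmannian $\Gr(2,4)$, and its general fiber is a toric surface, namely a del Pezzo surface of degree $6$. The first fibration has six reducible fibers, whereas the second has none in codimension one. The construction is a Hermitian variant of the classical quadric bundle structure on an intersection of three quadrics that contains a line \cite{Beauville}. It is combined with the fibration method of \cite{CTSSD}, \cite{Sk90}.

Section~\ref{sec.conic} contains preliminaries on the surfaces and their local points. In Section~\ref{sec.pencils} we study a family of pencils of conics attached to six points on a line, and in Section~\ref{sec.torsors} we identify the resulting del Pezzo fibration with a universal torsor, up to stable birational equivalence. The approximation theorems are proved in Section~\ref{sec.main}. Section~\ref{sec.random} treats random surfaces.

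\section{Conic bundles and local invariants}
\label{sec.conic}
Let $k$ be a field of characteristic zero. The surface \eqref{eqn.chatelet} is rational when $a$ is a square, so we assume throughout that $K:=k(\sqrt a)$ is a quadratic extension. Let $F\in k[s,t]$ be a binary sextic form with $\disc(F)\ne 0$. We write $X=X_F$ for the quotient of
\[
\{\,y^2-az^2=F(s,t)w^2\,\}\subset(\bA^2\setminus 0)\times(\bA^3\setminus 0)
\]
by the action $(s,t;y,z,w)\mapsto(\lambda s,\lambda t;\mu\lambda^3y,\mu\lambda^3z,\mu w)$ of $\bG_m^2$. This is a smooth projective surface, with a conic bundle $\pi\colon X\to\bP^1$ given by $(s:t)$. For $F=t^6P(s/t)$ it is a model of \eqref{eqn.chatelet}.

A singular fiber over a rational point of $\bP^1$ contains exactly one rational point, its node. We need to move such a point to a smooth fiber. The following computation is in the spirit of \cite{Mestre}.

\begin{lemm}
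\label{lem.node}
Let $M\in X(k)$ lie on a singular fiber. Then there is a $k$-morphism $\bP^1\to X$ which sends $\infty$ to $M$ and whose image is not contained in a fiber.
\end{lemm}

\begin{proof}
We choose coordinates so that $\pi(M)=(1:0)$ and
\[ F=t\cdot\Nm_{E/k}(s-\theta t), \]
where $E=k[\theta]$ is an \'etale algebra of degree $5$. Put $q=c\theta^2$ and $r_0=q^2+\theta$, with $c\in k^\times$. The elements $1$, $q$, $r_0$, $q^2$, $qr_0$ have the same span as $1$, $\theta$, $\theta^2$, $\theta^3+c^2\theta^6$, $\theta^4$, so we may fix $c$ for which they form a basis of $E$. We expand $r_0^2$ in this basis and complete the square. This gives $\gamma$, $d$, $b_0$, $b_1$, $b_2\in k$ such that $r:=r_0+\gamma q$ satisfies
\[
r^2=dq^2+b_2r+b_1q+b_0,\qquad q^2=r-\gamma q-\theta.
\]
Let $m$ be a variable, and define elements of $k(m)$ by
\[
\tau=\frac{m^2-d-a}{2a},\quad
\rho=d-a\tau^2,\quad
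\alpha=-\frac{\rho+b_2}{2},\quad
\beta=\frac{b_1-\gamma\rho}{2a\tau}.
\]
Then $\rho=m^2-a(\tau+1)^2$, and
\[
(r+\alpha)^2-a(\tau q+\beta)^2=\rho\,(x-\theta),\qquad
x:=\frac{b_0+\alpha^2-a\beta^2}{\rho}.
\]
Hence $F(x,1)=\Nm_{E/k}(x-\theta)$ is a norm from $K(m)$, and $x$ lifts to a morphism $\bP^1\to X$. As a function of $\tau$, the element $x$ has a double pole at infinity. So the morphism is not vertical, and it sends $m=\infty$ to a rational point over $(1:0)$, which has to be $M$.
\end{proof}

To a factor $G$ of $F$ of even degree we attach the quaternion class
\[ \cA_G:=(a,G/t^{\deg G})\in\Br(k(X)). \]
It is unchanged if $t$ is replaced by another linear form, and the equation of $X$ gives $\cA_G=\cA_{F/G}$. Since $G$ and $F/G$ have no common zero, we have $\cA_G\in\Br(X)$. Its value at a point over $(s:t)$, with $G(s,t)\ne0$, is $(a,G(s,t))$. Rescaling $G$ changes $\cA_G$ by a constant class.

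Now let $k$ be a number field and $v$ a place. For $M$, $M'\in X(k_v)$ we write
\[ M\sim_v M' \]
if $\cA_G(M)=\cA_G(M')$ for every factor $G\in k_v[s,t]$ of $F$ of even degree. The classes $\cA_G$ generate $\Br(X_{k_v})$ modulo constants \cite[\S 7.1]{Sk01}, so this is \emph{Brauer equivalence}. There are finitely many equivalence classes, and each is open and closed. If $a$ is a square in $k_v$, then all points are equivalent.

\begin{lemm}
\label{lem.good}
Let $v$ be a finite place, unramified in $K$. Suppose that $F$ has coefficients in $\cO_v$ and that $v(\disc(F))\le1$. Then all points of $X(k_v)$ are equivalent.
\end{lemm}

\begin{proof}
Let $F=GG'$, with $G$, $G'\in\cO_v[s,t]$ of positive even degree. Since $\Res(G,G')^2$ divides $\disc(F)$, the resultant is a unit. Thus, for primitive $(s,t)\in\cO_v^2$, one of $G(s,t)$ and $G'(s,t)$ is a unit, and therefore a local norm from $K$. So $\cA_G=\cA_{G'}$ vanishes on $X(k_v)$.
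\end{proof}

Suppose that $M_0\in X(k)$ lies on a smooth fiber. We choose coordinates with $\pi(M_0)=(1:0)$. Then $F(1,0)$ is a nonzero norm from $K$, and dividing $F$ by it gives an isomorphic conic bundle. We may therefore assume that
\begin{equation}
\label{eqn.normal}
\pi(M_0)=(1:0),\qquad F=\Nm_{L/k}(s-\theta t),
\end{equation}
where $L=k[\theta]$ is an \'etale algebra of degree $6$. We let $\xi\mapsto\bar\xi$ denote the conjugation of $L\otimes K$ over $L$.

\begin{lemm}
\label{lem.lift}
Assume \eqref{eqn.normal}. If $M\in X(k_v)$ lies on a smooth fiber and $M\sim_vM_0$, then there exist $s$, $t\in k_v$ and $\xi\in(L\otimes K\otimes k_v)^\times$ with
\[ \pi(M)=(s:t),\qquad \xi\bar\xi=s-\theta t. \]
\end{lemm}

\begin{proof}
We may assume that $a$ is not a square in $k_v$. Write $L\otimes k_v$ as a product of fields $L_j$, of degrees $d_j$, and put $G_j=\Nm_{L_j/k_v}(s-\theta t)$. Choose coordinates $(s,t)$ for $\pi(M)$, and let
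\[ \varepsilon_j:=(a,G_j(s,t))\in\Br(k_v)[2]=\bZ/2\bZ. \]
Corestriction is injective on Brauer groups of local fields, so $s-\theta t$ is a norm from $L_j\otimes K$ if and only if $\varepsilon_j=0$. We have $G_j(1,0)=1$ for all $j$. The hypothesis thus says that $\varepsilon_j=0$ when $d_j$ is even, and that $\varepsilon_i=\varepsilon_j$ when $d_i$ and $d_j$ are odd. Multiplying $(s,t)$ by an element of $k_v^\times$ that is not a norm from $K\otimes k_v$ adds $d_j$ to each $\varepsilon_j$. After doing this, if necessary, all $\varepsilon_j$ vanish.
\end{proof}

\section{Pencils of conics}
\label{sec.pencils}
In this section $k$ is algebraically closed, of characteristic zero.

\begin{lemm}
\label{lem.dP6}
Let $\Pi$ be a two-dimensional space of symmetric bilinear forms on $k^3$. Suppose that some member has rank $3$ and that every nonzero member has rank at least $2$. Then the scheme
\[
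S=\{\,(y',y'')\in\bP^2\times\bP^2\mid b(y',y'')=0\text{ for all }b\in\Pi\,\}
\]
is an integral surface, and the first projection $S\to\bP^2$ is birational. If $\bP(\Pi)$ has three distinct degenerate members, then $S$ is a smooth del Pezzo surface of degree $6$.
\end{lemm}

\begin{proof}
There are at most three degenerate members, and their kernels give at most three points of $\bP^2$. The first projection is an isomorphism over the complement of these points, and the fiber over each of them is a line. So $S$ is a complete intersection which is irreducible and generically reduced, hence integral.

If there are three distinct degenerate members, then in a suitable basis the equations are $\sum y_i'y_i''=\sum\lambda_iy_i'y_i''=0$, with distinct $\lambda_i$. At a singular point, $y'$ and $y''$ would lie in the kernel of the same member. They would then be the same coordinate point, which violates the first equation. Adjunction gives $-K_S=\cO(1,1)|_S$, of degree $6$.
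\end{proof}

Let $L=k^6$, with standard basis $e_1,\dots,e_6$ and unit element $1$. Let $\theta\in L$ have distinct coordinates, and put
\[
W:=\langle1,\theta\rangle,\qquad
W^\perp:=\Bigl\{\,u\in L\Bigm|\sum u_i=\sum\theta_iu_i=0\,\Bigr\}.
\]
A nonzero element of $W$ has at most one zero coordinate, and a nonzero element of $W^\perp$ has at most three. Let
\[ B\cong\Gr(2,4) \]
be the variety of four-dimensional subspaces $U$ with $W\subset U\subset L$. We view $U$ also as the line $\bP(U^\perp)$ in $\bP(W^\perp)=\bP^3$. For $u\in U^\perp$, the restriction to $U$ of
\[ b_u(y',y''):=\sum u_iy_i'y_i'' \]
has $1$ in its kernel. We obtain a pencil of conics in $\bP(U/k)=\bP^2$.

Let $B_1\subset B$ be the set of lines which
\begin{itemize}
\item pass through none of the $20$ points of $\bP(W^\perp)$ with three zero coordinates, and
\item lie in none of the planes $H_J:=\{\sum_{i\in J}u_i=0\}$, for $|J|=1$ or $2$.
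\end{itemize}
Each $H_J$ is a plane, since $\sum_{i\in J}e_i\notin W$. So $B\setminus B_1$ is closed of codimension $2$.

\begin{prop}
\label{prop.pencils}
For $U\in B_1$, every form $b_u$ with $0\ne u\in U^\perp$ has rank at least $2$ on $U/k$, and some $b_u$ has rank $3$. The open subset $B_2\subset B_1$ where the pencil has three distinct degenerate members is nonempty.
\end{prop}

\begin{proof}
Let $u$, $u'$ be a basis of $U^\perp$, and let $n\le2$ be the number of zero coordinates of $u$. The form $b_u$ has rank $6-n$ on $L$, and $1$ is an isotropic vector outside its kernel. Hence $b_u$ has rank $4-n$ on
\[ T:=\{\,y\in L\mid b_u(y,1)=0\,\}. \]
The space $U$ is the hyperplane $\sum u_i'y_i=0$ in $T$.

Suppose that $u_i=0$ for some $i$. Then $u_i'\ne0$, because the line is not contained in $H_{\{i\}}$. So $T=U\oplus ke_i$, with $e_i$ in the kernel of $b_u$. The rank on $U$ is therefore $4-n$, which is $3$ for $n=1$ and $2$ for $n=2$.

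Suppose that $n=0$. Then $b_u$ is nondegenerate on $T/k$, and $U/k$ is the orthogonal complement of the nonzero vector $u'/u\in T/k$. The rank on $U/k$ is $3$ if
\begin{equation}
\label{eqn.aniso}
\sum_i\frac{(u_i')^2}{u_i}\ne0,
\end{equation}
and $2$ otherwise.

To find a member of rank $3$, we choose $u'$ with no zero coordinate and substitute $u+\lambda u'$ for $u$ in \eqref{eqn.aniso}. The sum becomes
\[ \varphi(\lambda)=\sum_i\frac{u_i'}{\lambda+u_i/u_i'}. \]
Put $\lambda_0=-u_1/u_1'$, and let $J$ be the set of zero coordinates of $u+\lambda_0u'$, so that $|J|=1$ or $2$. The residue of $\varphi$ at $\lambda_0$ is $\sum_{i\in J}u_i'$. If it were zero, then both $u'$ and $u+\lambda_0u'$ would lie in $H_J$. So $\varphi\ne0$, and the general member has rank $3$.

Finally, the three lines
\[ \{u_1=u_2=0\},\qquad\{u_3=u_4=0\},\qquad\{u_5=u_6=0\} \]
in $\bP(W^\perp)$ are pairwise disjoint. Their common transversals form a ruling of a smooth quadric. At most one line of this ruling passes through a given point or lies in a given plane, so the general transversal belongs to $B_1$. Its three points of intersection with the given lines have $n=2$, and hence are degenerate members.
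\end{proof}

\section{Universal torsors}
\label{sec.torsors}
We return to an arbitrary field $k$ of characteristic zero, and assume \eqref{eqn.normal}. Let $W=\langle1,\theta\rangle\subset L$, and consider the $k$-variety
\[
V:=\{\,\xi\in(L\otimes K)^\times\mid\xi\bar\xi\in W\,\}.
\]
Over $\bar k$ we have $\xi=(\xi',\xi'')$, with $\xi'$, $\xi''\in(\bar k^\times)^6$ and $\xi\bar\xi=\xi'\xi''$. Writing $\xi\bar\xi=s-\theta t$ exhibits $V_{\bar k}$ as a $\bG_m^6$-torsor over $\{F\ne0\}\subset\bA^2$. So $V$ is smooth and geometrically integral, of dimension $8$, and it has the rational point $\xi=1$.

By the local description of torsors over conic bundles \cite[\S 2.6]{CTS87}, in the form given in \cite[Lemma 2.1]{STZ}, the universal torsor over $X$ with trivial fiber at $M_0$ is birational to $V\times\bA^2$.

The varieties $B_2\subset B_1\subset B$ of Section~\ref{sec.pencils} are defined over $k$. For $p$, $p'\in L$ and scalars $\alpha$, $\beta$ we have
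\begin{equation}
\label{eqn.shift}
(p+\alpha)^2-a(p'+\beta)^2=(p^2-ap'^2)+2\alpha p-2a\beta p'+(\alpha^2-a\beta^2).
\end{equation}
Thus for $U\in B$ and $y=p+\sqrt a\,p'\in U\otimes K$, the class of $y\bar y$ in $L/U$ depends only on the image of $y$ in $(U/k)\otimes K$. We define
\[
\cS:=\bigl\{\,(U,[y])\bigm|U\in B,\ \ [y]\in\rR_{K/k}\bP\bigl((U/k)\otimes K\bigr),\ \ y\bar y\in U\,\bigr\},
\]
with its projection $f\colon\cS\to B$, and put $\cS_i:=f^{-1}(B_i)$.

\begin{prop}
\label{prop.fibration}
With this notation:
\begin{itemize}
\item[(i)] The morphism $\cS_1\to B_1$ is flat and projective, with geometrically integral fibers.
\item[(ii)] The morphism $\cS_2\to B_2$ is smooth. Its fibers are del Pezzo surfaces of degree $6$, which are rational over any field containing $\sqrt a$.
\item[(iii)] The variety $V$ is $k$-birational to $\cS_2\times\bA^2$.
\end{itemize}
\end{prop}

\begin{proof}
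Over a field containing $\sqrt a$, the fiber of $f$ at $U$ is cut out in $\bP(U/k)\times\bP(U/k)$ by the condition $y'y''\in U$. Geometrically, this says that $b_u(y',y'')=0$ for all $u\in U^\perp$. The assertions about the fibers follow from Lemma~\ref{lem.dP6} and Proposition~\ref{prop.pencils}. Flatness holds because $\cS_1$ is a relative complete intersection. In particular, $\cS_1$ is geometrically integral, of dimension $6$.

For (iii), let $V^\circ\subset V$ be the open set of those $\xi=p+\sqrt a\,p'$ for which $p$ and $p'$ are linearly independent modulo $W$. It is nonempty, as it contains the geometric point
\[
\xi'=(2,\tfrac12,1,1,1,1),\qquad\xi''=(\tfrac12,2,1,1,1,1).
\]
To $\xi\in V^\circ$ we assign
\[ U=W+\langle p,p'\rangle,\qquad y=\xi\bmod K. \]
Conversely, let $(U,y)$ be a pair with $y\bar y\in U$, such that the two components of $y$ span $U/W$. By \eqref{eqn.shift}, there is a unique lift $\xi\in U\otimes K$ of $y$ with $\xi\bar\xi\in W$, obtained by solving an invertible system of two linear equations in $\alpha$ and $\beta$. Both constructions commute with multiplication by $K^\times$. So $V^\circ$ is a torsor under $\rR_{K/k}\bG_m$ over an open subscheme $\cS^\circ\subset\cS$, which is geometrically integral of dimension $6$. By Hilbert's Theorem~90, $V$ is birational to $\cS^\circ\times\bA^2$.

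It remains to see that $\cS^\circ$ meets $\cS_1$. A fiber of $f$ of dimension $4$ would give $U\cdot U\subset U$, which is impossible since $\theta\in U$ generates $L$. So $f^{-1}(B\setminus B_1)$ has dimension at most $2+3=5$, and it cannot contain $\cS^\circ$.
\end{proof}

\begin{rema}
The construction makes sense for $[L:k]=n\ge4$, and the fibers are then cut out by $n-4$ forms in $\bP^2\times\bP^2$. For $n=4$ one recovers the rationality of the torsors over Ch\^atelet surfaces \cite{CTSSD}. For $n=8$ there are four equations, and no surfaces are left to work with.
\end{rema}

\section{Weak approximation}
\label{sec.main}
Let $k$ be a number field. A smooth geometrically integral variety $Y$ with points over all $k_v$ satisfies weak approximation if $Y(k)$ is dense in $\prod_{v\in\Sigma}Y(k_v)$ for every finite set of places $\Sigma$. This property is a stable birational invariant. We use two known results.
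\begin{itemize}
\item Del Pezzo surfaces of degree $6$ over $k$ satisfy the Hasse principle and weak approximation; see, e.g., \cite[Thm.\ 2.1]{VA}.
\item If $Z\subset\bA^n$ is closed of codimension at least $2$, and $v_0$ is any place, then the rational points of $\bA^n\setminus Z$ are dense in its adelic points away from $v_0$ \cite{CX}, \cite{Wei}.
\end{itemize}

\begin{theo}
\label{thm.torsor}
The variety $V$ satisfies weak approximation. For every separable binary sextic $F$, so does every universal torsor over $X_F$ that has a rational point.
\end{theo}

\begin{proof}
Since $V$ has a smooth rational point, $V(k_v)$ is Zariski dense for all $v$. By Proposition~\ref{prop.fibration}~(iii), we have $\cS_2(k_v)\ne\emptyset$ for all $v$, and it suffices to prove weak approximation for $\cS_2$.

Let $A\subset(L/W)^2\cong\bA^8$ be the open set of linearly independent pairs whose span defines a point of $B_1$. The dependent pairs have codimension $3$, and $B\setminus B_1$ has codimension $2$, so the complement of $A$ has codimension $2$. The family $\cS\times_BA\to A$ extends to a flat projective family with geometrically integral fibers over a model of $A$ over some ring of $\Sigma_0$-integers, where $\Sigma_0$ is finite and contains the archimedean places. After enlarging $\Sigma_0$, the Lang--Weil estimates give a smooth point on every fiber over the residue field of every $v\notin\Sigma_0$. By Hensel's lemma,
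\begin{equation}
\label{eqn.hensel}
\text{the fiber over any point of $A(\cO_v)$ has a $k_v$-point, for $v\notin\Sigma_0$.}
\end{equation}

Let $m_v\in\cS_2(k_v)$ be given for $v$ in a finite set $\Sigma$, which we may assume to contain $\Sigma_0$. We lift $f(m_v)$ to $b_v\in A(k_v)$, and choose a place $v_0\notin\Sigma$ that splits in $K$. By strong approximation, there is a point $b\in A(k)$ which is as close as we wish to $b_v$ for $v\in\Sigma$ and lies in $A(\cO_v)$ for $v\notin\Sigma\cup\{v_0\}$. Its image in $B$ then lies in $B_2$, so the fiber $S$ is a del Pezzo surface of degree $6$.

For $v\in\Sigma$, the surface $S$ has a $k_v$-point close to $m_v$, by the implicit function theorem. It has a point at $v_0$ by Proposition~\ref{prop.fibration}~(ii), and at all other places by \eqref{eqn.hensel}. Hence $S$ has a rational point close to $m_v$ for all $v\in\Sigma$. This proves the first assertion.

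Now let a universal torsor have a rational point, lying over $M\in X(k)$. The fibers of a torsor under a torus are isomorphic at all rational points of $\bP^1$ \cite{CTS87}. By Lemma~\ref{lem.node}, we may therefore assume that $M$ lies on a smooth fiber. Taking $M_0=M$ in \eqref{eqn.normal}, we find that the torsor is birational to $V\times\bA^2$.
\end{proof}

We can now describe the closure of the set of rational points.

\begin{theo}
\label{thm.main}
Let $k$ be a number field, $F$ a separable binary sextic over $k$, and $X=X_F$. A point $(M_v)\in X(\Ad_k)$ lies in the closure of $X(k)$ if and only if there exists $M\in X(k)$ with $M\sim_vM_v$ for all $v$.
\end{theo}

\begin{proof}
By Lemma~\ref{lem.good}, the relations $\sim_v$ partition $X(\Ad_k)$ into finitely many open sets, which we call \emph{adelic classes}. This gives the forward implication.

Conversely, let $M$ be given. Since $\Br(\bP^1_{k_v})=\Br(k_v)$, Lemma~\ref{lem.node} allows us to assume that $M$ lies on a smooth fiber. We take $M_0=M$ in \eqref{eqn.normal}. Let $\Sigma$ be a finite set of places. After a small perturbation, the points $M_v$ with $v\in\Sigma$ also lie on smooth fibers. Lemma~\ref{lem.lift} gives points $\xi_v\in V(k_v)$ over $\pi(M_v)$, and by Theorem~\ref{thm.torsor} we can approximate them by some $\xi\in V(k)$.

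Write $\xi\bar\xi=s-\theta t$. Then $(s:t)$ is close to $\pi(M_v)$ for $v\in\Sigma$, and
\[ F(s,t)=\Nm_{K/k}\bigl(\Nm_{L\otimes K/K}(\xi)\bigr)\ne0. \]
So the fiber of $\pi$ over $(s:t)$ is isomorphic to $\bP^1_k$. It contains a $k_v$-point close to $M_v$ for each $v\in\Sigma$, and weak approximation on this fiber finishes the proof.
\end{proof}

\begin{coro}
\label{cor.main}
For $X=X_F$ the following hold.
\begin{itemize}
\item[(i)] The set $X(k)$ is dense in $X(\Ad_k)^{\Br}$ if and only if it meets each of the finitely many adelic classes contained in $X(\Ad_k)^{\Br}$.
\item[(ii)] Suppose that $F$ has integral coefficients and $X(k)\ne\emptyset$. Then weak approximation holds away from the archimedean places, the places ramified in $K$, and the places with $v(\disc(F))\ge2$.
\item[(iii)] If $k=\bQ$, then the closure of $X(\bQ)$ in $X(\bR)$ is a union of connected components, as in Mazur's conjecture \cite{Mazur}.
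\end{itemize}
\end{coro}

\begin{proof}
All three assertions follow from Theorem~\ref{thm.main}. For (i), note that $X(\Ad_k)^{\Br}$ is a union of adelic classes. For (ii), use Lemma~\ref{lem.good}. For (iii), use that the real equivalence classes are open and closed.
\end{proof}

When $\deg P=5$, the fiber at infinity is singular, so there is always a rational point.

\begin{exam}
\label{exa.solvable}
Let $P$ be an irreducible quintic with solvable Galois group, whose splitting field contains $K$. Then $X$ satisfies weak approximation. To see this, it suffices to check that $\sim_v$ is trivial whenever $a$ is not a square in $k_v$.

If $P$ is irreducible over $k_v$, then $F$ has no proper factor of positive even degree. Otherwise, since the Galois group has order $10$ or $20$, the decomposition group fixes one root and acts freely on the other four. So $F$ is the product of two linear forms and of factors which, up to constants, are norms of forms over $k_v(\sqrt a)$. For a factor $G$ of even degree, either $G$ or $F/G$ is a product of factors of the second kind. Hence $\cA_G$ is constant.

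The analogous surfaces with $\deg P=3$ are the stably rational surfaces of \cite{BCTSSD}. We do not know whether those with $\deg P=5$ are stably rational.
\end{exam}

\begin{exam}
\label{exa.S5}
We verify weak approximation over $\bQ$ for
\[ y^2+z^2=x^5-x-1. \]
Here $F=t(s^5-st^4-t^5)$ has discriminant $\pm19\cdot151$, so $\sim_p$ is trivial for odd $p$, by Lemma~\ref{lem.good}. It is also trivial over $\bR$, as in Example~\ref{exa.solvable}, because $P$ has only one real root. We have
\[ x^5-x-1\equiv(x^2+x-1)(x^3-x^2+2x+1)\pmod 4, \]
and both factors are irreducible modulo $2$. So there are at most two classes in $X(\bQ_2)$. They are distinguished by the Hilbert symbol $(-1,G(s,t))_2$, where $G\equiv s^2+st-t^2\pmod4$ is the quadratic factor of $F$. The values
\[ F(2,1)=29,\qquad F(9,2)=2\cdot113\cdot521 \]
are sums of two squares, while $G(2,1)\equiv1$ and $G(9,2)\equiv3\pmod4$. Thus both adelic classes contain rational points, and Theorem~\ref{thm.main} applies.
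\end{exam}

\section{Random Ch\^atelet surfaces}
\label{sec.random}
Let $k=\bQ$, and fix an integer $a$ that is not a square. We identify integral binary sextics, and integral polynomials of degree at most $6$, with $\bZ^7$. Densities are taken with respect to the height $H(F)$, the largest absolute value of a coefficient.

\begin{theo}
\label{thm.random}
The set of $F\in\bZ^7$ such that $X_F(\bQ)$ is dense in $X_F(\Ad_\bQ)$ has density $1$.
\end{theo}

The surface $X_F$ has an adelic point for a positive proportion of $F$. For example, it suffices that $F$ be primitive, with $F(1,0)$ positive and congruent to $1$ modulo $120a$. Indeed, $F(1,0)$ is then a square over $\bR$ and at the primes dividing $30a$, and at every other prime $F$ takes a unit value.

The proof uses two results from analytic number theory.
\begin{itemize}
\item[({\bf P})] Skorobogatov and Sofos \cite{SS}: the polynomials in $\bZ[m]$ of degree $6$ that have positive leading coefficient, have no fixed prime divisor, and take no prime value at an integer $m\ge0$ form a set of density $0$.
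\item[({\bf D})] The tail estimate of Bhargava, Shankar, and Wang \cite{BSW}: the upper density of the set of $F\in\bZ^7$ with $p^2\mid\disc(F)$ for some prime $p>z$ tends to $0$ as $z\to\infty$.
\end{itemize}
The passage from prime values to rational points follows \cite{CTS82} and \cite{SS}. On a set of density $1$, it can meet only finitely many approximation conditions. By Theorem~\ref{thm.main}, finitely many are enough.

Let $\Sigma$ be a finite set of places containing $\infty$ and the primes dividing $30a$. Put
\[
\cF_\Sigma:=\{\,F\in\bZ^7\mid p^2\nmid\disc(F)\text{ for all }p\notin\Sigma\,\},
\]
and let
\[ \Omega\subset\bR^7\times\prod_{p\in\Sigma}\bZ_p^7 \]
be the open set of tuples of forms with nonzero discriminant. We embed $\cF_\Sigma$ diagonally in $\Omega$, and let $\bR_{>0}$ act on $\Omega$ by scaling the real component.

\begin{lemm}
\label{lem.random}
Every $(\Phi_v)\in\Omega$ has an $\bR_{>0}$-invariant open neighborhood $\Omega'$ with the following property. For all $F\in\cF_\Sigma\cap\Omega'$ outside a set of density $0$, the set $X_F(\bQ)$ meets every product of equivalence classes in $\prod_{v\in\Sigma}X_F(\bQ_v)$.
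\end{lemm}

\begin{proof}
For $F$ near $\Phi_v$, the irreducible factors of $\Phi_v$ over $\bQ_v$ deform continuously to the irreducible factors of $F$. So the factors $G$ of even degree are indexed by a fixed finite set, and $M\mapsto(\cA_G(M))_G$ is a locally constant function on the $\bQ_v$-points of the total space of the family $(X_F)$. As this family is smooth and proper, the set of values on $X_F(\bQ_v)$ is independent of $F$ near $\Phi_v$. Positive real scaling has no effect on it. For small $\Omega'$, the products of classes are thus indexed by a fixed finite set, and it suffices to treat one of them, say $\prod_{v\in\Sigma}C_v$.

By weak approximation on $\bP^1$, there is a primitive $e\in\bZ^2$ such that, for each $v\in\Sigma$, the fiber of $X_{\Phi_v}$ over $e$ is smooth and meets $C_v$. This property of a vector depends only on the square classes of the values of the irreducible factors on it. We complete $e$ to a basis $e$, $e'$ of $\bZ^2$. After adding a large multiple of $e$ to $e'$, we may assume that $\Phi_\infty$ has no nontrivial zero on the closed cone spanned by $e$ and $e'$.

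Let $N$ be a product of high powers of the primes in $\Sigma$. We shrink $\Omega'$ so that the following hold for all $F\in\cF_\Sigma\cap\Omega'$ and all primes $p\in\Sigma$:
\begin{itemize}
\item $F$ has the sign of $\Phi_\infty(e)$ at every nonzero point of the cone;
\item $v_p(F(e))=v_p(\Phi_p(e))$;
\item $G(e+Nme')\in G(e)\bigl(1+8p\,\bZ_p[m]\bigr)$ for each irreducible factor $G$ of $F$ over $\bQ_p$.
\end{itemize}
Then for every integer $m\ge0$, the fiber of $X_F$ over $e+Nme'$ is smooth, and for $v\in\Sigma$ its set of $\bQ_v$-points is a nonempty subset of $C_v$.

Let $c=\pm\prod_{p\in\Sigma}p^{v_p(\Phi_p(e))}$, with the sign of $\Phi_\infty(e)$, and put
\[ Q_F(m):=F(e+Nme')/c. \]
This is an integral polynomial of degree $6$ with positive leading coefficient, and its values are divisible by no prime in $\Sigma$. Let $p\notin\Sigma$. Then $F$ is nonzero modulo $p$, since $F\in\cF_\Sigma$, and $e$, $Ne'$ form a basis modulo $p$. So $Q_F$ is nonzero modulo $p$, and as $p\ge7$, it does not vanish at all residues. Hence $Q_F$ has no fixed prime divisor.

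The map $F\mapsto Q_F$ is injective and linear, so it increases heights by at most a bounded factor. By ({\bf P}), for $F$ outside a set of density $0$ there is an $m\ge0$ with
\[ F(e+Nme')=c\ell,\qquad\ell\text{ prime}. \]
The conic $y^2-az^2=c\ell w^2$ has points at all places of $\Sigma$, and good reduction outside $\Sigma\cup\{\ell\}$. By Hilbert reciprocity it has a point at $\ell$ as well. So it has a rational point, which lies in $\prod_{v\in\Sigma}C_v$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.random}]
Let $\varepsilon>0$. By ({\bf D}), we may choose $\Sigma$ so that the complement of $\cF_\Sigma$ has upper density less than $\varepsilon$. The zero set of the discriminant has measure zero over $\bR$ and over each $\bZ_p$. So for small $\delta>0$, the conditions
\[
|\disc(F)|\ge\delta H(F)^{10},\qquad|\disc(F)|_p\ge\delta\quad(p\in\Sigma)
\]
hold outside a set of upper density less than $\varepsilon$. They define a subset of $\Omega$ that is compact modulo $\bR_{>0}$, and we cover it by finitely many neighborhoods from Lemma~\ref{lem.random}.

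It follows that, outside a set of upper density at most $2\varepsilon$, we have $F\in\cF_\Sigma$ and $X_F(\bQ)$ meets every product of classes at the places of $\Sigma$. For $p\notin\Sigma$ the relation $\sim_p$ is trivial, by Lemma~\ref{lem.good}. So $X_F(\bQ)$ meets every adelic class, and it is dense in $X_F(\Ad_\bQ)$ by Theorem~\ref{thm.main}. Since $\varepsilon$ was arbitrary, the theorem follows.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Beauville}
A.~Beauville.
Vari\'et\'es de Prym et jacobiennes interm\'ediaires.
\emph{Ann. Sci. \'Ecole Norm. Sup. (4)}, 10:309--391, 1977.

\bibitem{BCTSSD}
A.~Beauville, J.-L. Colliot-Th\'el\`ene, J.-J. Sansuc, and P.~Swinnerton-Dyer.
Vari\'et\'es stablement rationnelles non rationnelles.
\emph{Ann. of Math. (2)}, 121:283--318, 1985.

\bibitem{BSW}
M.~Bhargava, A.~Shankar, and X.~Wang.
Squarefree values of polynomial discriminants II.
\emph{Forum Math. Pi}, 13, 2025.

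\bibitem{BMS}
T.~D. Browning, L.~Matthiesen, and A.~N. Skorobogatov.
Rational points on pencils of conics and quadrics with many degenerate fibers.
\emph{Ann. of Math. (2)}, 180:381--402, 2014.

\bibitem{BST}
T.~Browning, E.~Sofos, and J.~Ter\"av\"ainen.
Bateman--Horn, polynomial Chowla and the Hasse principle with probability 1.
arXiv:2212.10373.

\bibitem{CX}
Y.~Cao and F.~Xu.
Strong approximation with Brauer--Manin obstruction for toric varieties.
\emph{Ann. Inst. Fourier}, 68:1879--1908, 2018.

\bibitem{CT90}
J.-L. Colliot-Th\'el\`ene.
Surfaces rationnelles fibr\'ees en coniques de degr\'e 4.
In \emph{S\'eminaire de Th\'eorie des Nombres, Paris 1988--1989}, Progr. Math. 91, pages 43--55. Birkh\"auser, 1990.

\bibitem{CTS82}
J.-L. Colliot-Th\'el\`ene and J.-J. Sansuc.
Sur le principe de Hasse et l'approximation faible, et sur une hypoth\`ese de Schinzel.
\emph{Acta Arith.}, 41:33--53, 1982.

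\bibitem{CTS87}
J.-L. Colliot-Th\'el\`ene and J.-J. Sansuc.
La descente sur les vari\'et\'es rationnelles, II.
\emph{Duke Math. J.}, 54:375--492, 1987.

\bibitem{CTSSD}
J.-L. Colliot-Th\'el\`ene, J.-J. Sansuc, and P.~Swinnerton-Dyer.
Intersections of two quadrics and Ch\^atelet surfaces, I, II.
\emph{J. Reine Angew. Math.}, 373:37--107 and 374:72--168, 1987.

\bibitem{DSW}
J.~Demeio, S.~Streeter, and R.~Winter.
Weak weak approximation and the Hilbert property for degree 2 del Pezzo surfaces.
\emph{Proc. Lond. Math. Soc. (3)}, 128, 2024.

\bibitem{Diao}
Y.~Diao.
Liouville function, von Mangoldt function and norm forms at random binary forms.
Preprint, 2025.

\bibitem{KM}
J.~Koll\'ar and M.~Mella.
Quadratic families of elliptic curves and unirationality of degree 1 conic bundles.
\emph{Amer. J. Math.}, 139:915--936, 2017.

\bibitem{Mazur}
B.~Mazur.
The topology of rational points.
\emph{Experiment. Math.}, 1:35--45, 1992.

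\bibitem{Mestre}
J.-F. Mestre.
Annulation, par changement de variable, d'\'el\'ements de $\mathrm{Br}_2(k(x))$ ayant huit p\^oles, \`a r\'esidu constant.
\emph{C. R. Acad. Sci. Paris S\'er. I Math.}, 319:1147--1149, 1994.

\bibitem{SalSk}
P.~Salberger and A.~N. Skorobogatov.
Weak approximation for surfaces defined by two quadratic forms.
\emph{Duke Math. J.}, 63:517--536, 1991.

\bibitem{STZ}
F.~Scavia, Yu. Tschinkel, and Zh. Zhang.
Stably irrational universal torsors over geometrically rational surfaces.
arXiv:2612.51127.

\bibitem{Sk90}
A.~N. Skorobogatov.
On the fibration method for proving the Hasse principle and weak approximation.
In \emph{S\'eminaire de Th\'eorie des Nombres, Paris 1988--1989}, Progr. Math. 91, pages 205--219. Birkh\"auser, 1990.

\bibitem{Sk01}
A.~N. Skorobogatov.
\emph{Torsors and rational points}.
Cambridge Tracts in Math. 144. Cambridge Univ. Press, 2001.

\bibitem{SS}
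A.~N. Skorobogatov and E.~Sofos.
Schinzel Hypothesis on average and rational points.
\emph{Invent. Math.}, 231:673--739, 2023.

\bibitem{SD}
P.~Swinnerton-Dyer.
Rational points on some pencils of conics with 6 singular fibres.
\emph{Ann. Fac. Sci. Toulouse Math. (6)}, 8:331--341, 1999.

\bibitem{TZ}
Yu. Tschinkel and Zh. Zhang.
Universal torsors over quartic del Pezzo surfaces and stable rationality.
arXiv:2608.20029.

\bibitem{VA}
A.~V\'arilly-Alvarado.
Arithmetic of del Pezzo surfaces.
In \emph{Birational geometry, rational curves, and arithmetic}, pages 293--319. Springer, 2013.

\bibitem{Wei}
D.~Wei.
Strong approximation for a toric variety.
\emph{Acta Math. Sin. (Engl. Ser.)}, 37:95--103, 2021.

\end{thebibliography}

\end{document}
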